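\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title[Squares in arithmetic progressions]{On squares in arithmetic progressions:\\ an asymptotic formula and the extremal progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q(N;q,a)$ count the squares among $qn+a$, $0\le n<N$. We prove an asymptotic formula for $Q(N;q,a)$, uniform in $q$ and $a$, with error term $O(N^{0.4711})$. This error is a power of $N$ below the bound $O(\sqrt N)$ conjectured by Rudin. For every large $N$ we deduce the complete list of progressions with the most squares. In particular, the Strong and Super--Strong Rudin's Conjectures hold for all but finitely many $N$.
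\end{abstract}

\maketitle

\section{Introduction}

Since Fermat it has been known that four distinct squares never form an arithmetic progression. More generally, one expects every progression to contain few squares. For integers $q\ne0$ and $a$, let $Q(N;q,a)$ be the number of $n\in\{0,\dots,N-1\}$ such that $qn+a$ is a square, and let $Q(N)=\max_{q,a}Q(N;q,a)$. Rudin \cite{Ru} conjectured that $Q(N)=O(\sqrt N)$.

Szemer\'edi \cite{Sz} showed that $Q(N)=o(N)$. Bombieri, Granville and Pintz \cite{BGP} obtained $Q(N)\le N^{2/3+o(1)}$, and Bombieri and Zannier \cite{BZ} lowered the exponent to $3/5$. For results with restrictions on $q$, see \cite{BD,No}. Recently Kravatskiy \cite{Kr} deduced Rudin's bound from the $abc$ conjecture.

The Strong Rudin's Conjecture says that $Q(N)=Q(N;24,1)$ for $N\ge6$. The squares of $24n+1$ occur at the generalized pentagonal numbers $\mathcal{GP}_k=k(3k-1)/2$, $k\in\bZ$. The Super--Strong Conjecture of Gonz\'alez-Jim\'enez and Xarles \cite{GX} adds that $24n+1$ is essentially the only extremal progression when $N=\mathcal{GP}_k+1\ge8$. They proved both statements for $N\le52$.

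Let $\varrho(q,a)$ be the number of solutions of $x^2\equiv a\pmod q$, write $x_+=\max(x,0)$, and put
$$\theta=\frac{2+\sqrt{17}}{13}=0.47100\ldots$$
Our main result is the following. It is unconditional.

\begin{thm}\label{main}
There is an absolute constant $N_0$ such that the following hold.
\begin{itemize}
\item[(A)] For every $\eps>0$, uniformly in $N\ge1$, $q\ge1$ and $a\in\bZ$,
$$Q(N;q,a)=\frac{\varrho(q,a)}q\Big(\sqrt{(a+qN)_+}-\sqrt{a_+}\Big)+O_\eps(N^{\theta+\eps}).$$
\item[(S)] If $N\ge N_0$, then $Q(N)=Q(N;24,1)$. Let $N^-$ be the largest generalized pentagonal number less than $N$. The pairs $(q,a)$ with $q>0$ and $\gcd(q,a)$ squarefree that attain $Q(N)$ are the pairs $(24,1-24j)$ with $0\le j<N-N^-$, together with $(24,25)$ if $N$ is a generalized pentagonal number.
\item[(SS)] If $N=\mathcal{GP}_k+1\ge N_0$, then $(24,1)$ is the only such pair.
\end{itemize}
\end{thm}

As in the conditional arguments of \cite{CG,Kr}, the point is to bound $q$. We do so for progressions with far fewer than $\sqrt N$ squares.

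\begin{thm}\label{height}
Let $\theta<\alpha<1/2$. There is a constant $C$ such that, if $N\ge C$, $q>0$, $\gcd(q,a)=1$ and $Q(N;q,a)\ge N^\alpha+2$, then $q\le N^C$.
\end{thm}

Suppose that $q$ is larger. In section \ref{five} we show that few small primes divide $q$. In section \ref{hodge} the Hodge index theorem gives an inequality for each covering of the line in which two given points split. Applied to a Golod--Shafarevich tower, it bounds $\log\log q$ (section \ref{towers}). In the remaining range we show that most of $\log q$ comes from large prime powers (section \ref{large}), and that this contradicts the inequality for double coverings (section \ref{end}).

\section{Preliminaries: normalizations, signs and notations}

We argue by contradiction. If Theorem \ref{height} fails for $\alpha$, there is a sequence of examples with $N\to\infty$ and $\log q/\log N\to\infty$. Up to the end of section \ref{end}, asymptotic notation refers to this sequence, and constants may depend on all fixed parameters.

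At most one term of the progression lies in $[0,q)$. After discarding it and translating, we have $a\ge q$ and a set $I\subset\{0,\dots,N-1\}$ with
$$0\in I,\qquad \#I=m=\lceil N^\alpha\rceil,\qquad a+qi=x_i^2,\quad x_i>0\quad(i\in I).$$
Put
$$h=\log(a+qN),\qquad L=\log h,\qquad\text{so that }h/\log N\to\infty .$$
On the projective line with coordinate $t$ we consider the points
$$P:t=a/q,\qquad T:t=\infty,\qquad B_i:t=-i\quad(i\in I).$$
Thus $P$ represents our progression and $T$ the constant one.

We attach a sign vector $\epsilon_v\in\{\pm1\}^I$ and a weight $w_v$ to certain places $v$.
\begin{itemize}
\item For an odd prime $p\mid q$, let $x_i\equiv\epsilon_p(i)x_0\pmod p$ and $w_p=v_p(q)\log p$.
\item If $8\mid q$, let $x_i\equiv\epsilon_2(i)x_0\pmod4$ and $w_2=(v_2(q)-2)\log2$.
\item Let $\epsilon_\infty=1$, and let $w_\infty$ be the value at $P$ of the Green function of $\Omega=\bP^1(\mathbb C)\setminus[-N,0]$ with pole $T$. Thus $w_\infty=\log(1+a/(qN))+O(1)$.
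\end{itemize}
The measure $\nu=\sum_vw_v\delta_{\epsilon_v}$ has mass $H=h+O(\log N)\sim h$. Its Fourier coefficients are
$$\widehat\nu(S)=\sum_vw_v\prod_{i\in S}\epsilon_v(i)\qquad(S\subset I).$$
We write $\chi_p$ for the Legendre symbol modulo $p$. Note that $I$ meets at most $(p+1)/2$ classes modulo an odd prime $p\nmid q$.

\section{Five squares: the small primes dividing the difference}\label{five}

\begin{prop}\label{small}
We have $\sum_{p\mid q,\ p\le N}(\log p)/p=o(\log N)$.
\end{prop}

The points $P$ and $T$ are congruent modulo every $p\mid q$. Following the method of Faltings \cite{Fa}, we tell them apart by Galois representations. A \emph{quintuple} will mean five distinct elements $i_k=b+Dn_k$ of $I$, where $b$, $D\ge1$ and $n_0,\dots,n_4\in[0,N]$ are integers. We put $\Delta=2\prod_{k<l}|n_k-n_l|$.

\begin{lemma}\label{field}
For every $\eta>0$ there is an $M$ with the following property. For $N$ large and every quintuple, there is a Galois extension of $\bQ$, unramified outside $\Delta$, whose group is a $2$-group of order at most $M$, and in which the Frobenius classes of all primes $p\mid q$, $p\nmid\Delta$, together have density at most $\eta$.
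\end{lemma}

\begin{proof}
\emph{Step 1: cross-ratios.} We use an unramified correspondence with the Fermat quartic, in the spirit of \cite{BT}; a related quartic equation occurs in \cite{Kr}. Let $K$ be generated by $\zeta_8$ and the $\sqrt{n_k-n_0}$. For $1\le k\le4$ put
$$Y_k=\pm\frac{x_{i_k}}{x_{i_0}\sqrt{n_k-n_0}},\qquad\text{so that}\qquad Y_k^2=\frac1{n_k-n_0}+\frac{qD}{x_{i_0}^2}.$$
Let $\Xi_P\subset K$ be the set of values, over all choices of signs, of
$$\xi=\frac{(Y_1-Y_2)(Y_3-Y_4)}{(Y_1-Y_3)(Y_2-Y_4)}.$$
Define $\Xi_T$ in the same way from $Y_k=\pm1/\sqrt{n_k-n_0}$, and let $\Xi=\Xi_P\cup\Xi_T$. Both sets are Galois stable.

Let $\fp\nmid\Delta$ be a prime of $K$. In both cases the $Y_k^2-Y_l^2$ are $\fp$-units. If the $Y_k$ are integral, then $\xi$ and $1-\xi$ are units. Otherwise all $Y_k$ have the same valuation $-e$, and there are signs $s_k$ with $v_\fp(Y_k-Y_l)=es_ks_l$. Then $v_\fp(\xi)=e(s_1-s_4)(s_2-s_3)$. Since $1-\xi$ is also a cross-ratio,
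\begin{equation}\label{four}
v_\fp(\xi)\equiv v_\fp(1-\xi)\equiv0\pmod4\qquad(\xi\in\Xi,\ \fp\nmid\Delta).
\end{equation}
If moreover $\fp\mid q$, each element of $\Xi_P$ is congruent to an element of $\Xi_T$, and none reduces to $0$, $1$ or $\infty$.

The elements of $\Xi_T$ have logarithmic height $O(\log N)$. On the other hand, $(Y_1-Y_2)^2/(Y_1+Y_2)^2$ is a product, with exponents $\pm1$, of the four values of $\xi$ obtained by changing the signs of $Y_2$ and $Y_4$. As $x_{i_1}^2/x_{i_2}^2$ has height $h+O(\log N)$, some $\xi_0\in\Xi_P$ has height $\gg h$.

\emph{Step 2: representations.} Let $A_\xi$ be the Prym variety of the curve $y^8=x(x-1)(x-\xi)$ over its quotient by $y\mapsto-y$. We use the following standard facts on this hypergeometric family (see \cite{DM}). It is a non-isotrivial abelian scheme of dimension $4$ over $\bP^1\setminus\{0,1,\infty\}$ over $\bZ[\zeta_8,1/2]$. The automorphism $\zeta:y\mapsto\zeta_8y$ acts on its differentials with eigenvalues $\zeta_8^{-1},\zeta_8^{-3},\zeta_8^{-5},\zeta_8^{-7}$, of multiplicities $0,1,1,2$. Its $2$-adic Tate module has rank two over $\bZ_2[\zeta]$. The local monodromies at $0,1,\infty$ have finite order, and order $4$ in $\PGL_2$.

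Put $F=\bQ_2(\zeta)$. For $\xi\in\Xi$ let $\rho_\xi:G_K\to\mathrm{GL}_2(\bZ_2[\zeta])$ be the action on the Tate module, and let $r_\xi$ be its three-dimensional adjoint, with image in $\PGL_2$.

The image of $\rho_\xi$ is pro-$2$. Indeed, the $(1-\zeta)$-torsion of the Jacobian is generated by differences of the four ramification points. So $G_K$ acts trivially on the graded pieces of the $(1-\zeta)$-adic filtration of the Tate module of the Jacobian.

Also, $r_\xi$ is unramified outside $\Delta$. Indeed, by Abhyankar's lemma and purity, the pull-back of the adjoint sheaf under $\xi=u^4$ extends to the smooth projective curve $u^4+v^4=1$ over $\bZ[\zeta_8,1/2]$. By \eqref{four}, $\xi$ lifts to this curve over an extension unramified outside $\Delta$.

Conjugation by $G_\bQ$ permutes the $r_\xi$, up to automorphisms of $F$. Hence the compositum of the fields they cut out is Galois over $\bQ$ and unramified outside $\Delta$, with a pro-$2$ group $G$. Let $G_1\subset G$ consist of the elements fixing $K$ on which every $r_\xi$ is trivial modulo $4$. Let $G_2\subset G_1$ be the common kernel of the $r_\mu$, $\mu\in\Xi_T$. Both are normal in $G$, and $G_1$ has bounded index.

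\emph{Step 3: $r_{\xi_0}(G_2)$ is Zariski dense in $\PGL_2$.} In a non-isotrivial family over a curve, the Faltings height and the height of the parameter are comparable up to constants \cite{Fa}. So $A_{\xi_0}$ has height $\gg h$, while the $A_\mu$ have height $O(\log N)$.

If $r_{\xi_0}(G_1)$ were not dense, the semisimplicity and Tate theorems of \cite{Fa} would show that $A_{\xi_0}$ has complex multiplication. This is impossible for large $N$: only finitely many CM abelian varieties of given dimension, up to $\overline\bQ$-isomorphism, are defined over fields of bounded degree \cite[Theorem 2.5]{OS}. The normal subgroup $r_{\xi_0}(G_2)$ is therefore dense or trivial.

Suppose it is trivial. Then $r_{\xi_0}$ maps $\mathrm{Lie}(G_1/G_2)\otimes_{\bQ_2}\overline F$ onto $\mathfrak{sl}_2$. In this Lie algebra the kernels of the maps $\iota r_\mu$, for $\mu\in\Xi_T$ and $\iota\in\mathrm{Gal}(F/\bQ_2)$, intersect in $0$. They cannot all map onto $\mathfrak{sl}_2$, since their iterated bracket would too. So one of them maps to $0$, and $r_{\xi_0}\cong\iota r_\mu$ on an open subgroup.

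By the multiplicities above, $\iota r_\xi$ has non-zero Hodge--Tate weights at an embedding $K\to\overline F$ exactly when $\iota(\zeta)$ is the image of $\zeta_8^{\pm3}$. Hence $\iota(\zeta)=\zeta^{\pm1}$, and the polarization gives $\iota r_\mu\cong r_\mu$. Thus $\rho_{\xi_0}$ is a twist of $\rho_\mu$ on an open subgroup. The determinant of our rank two sheaf has finite geometric monodromy, so $\det\rho_{\xi_0}/\det\rho_\mu$ has finite order, and so does the twist. By \cite{Fa}, $A_{\xi_0}$ and $A_\mu$ are isogenous over $\overline\bQ$, hence over their joint $3$-torsion field. By \cite{MW} there is an isogeny of degree polynomial in the height of $A_\mu$. Then $A_{\xi_0}$ has height $O(\log N)$, a contradiction.

\emph{Step 4: a function vanishing at Frobenius elements.} Squares in $G$ fix $K$, so we may define
$$f(\sigma)=\prod_{\mu\in\Xi_T}\big(\tr r_{\xi_0}(\sigma^2)-\tr r_\mu(\sigma^2)\big)\qquad(\sigma\in G).$$
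By Step 1, $f$ vanishes at every Frobenius element of a prime $p\mid q$, $p\nmid\Delta$.

We claim that $f$ vanishes identically on no coset $\sigma G_2$. For $g\in G_2$ the trace of $r_\mu((\sigma g)^2)$ is constant, while
$$r_{\xi_0}((\sigma g)^2)=r_{\xi_0}(\sigma^2)\,r_{\xi_0}(\sigma^{-1}g\sigma)\,r_{\xi_0}(g).$$
By Step 3 and Goursat's lemma, the last two factors range over a dense subset of $\PGL_2^2$ or of the graph of an inner automorphism. Both varieties are irreducible, and the trace is non-constant on both. (On the graph it takes the form $\tr(Cx^2)$ after a translation, and squares are dense.) This proves the claim.

\emph{Step 5: uniformity.} Multiply $f$ by a constant on each coset of $G_1$, so that its maximum absolute value on each coset is $1$. Fix $\sigma$ with $|f(\sigma)|=1$ and $g\in G_1$. The function $\varphi(j)=f(\sigma g^j)$ on $\bZ_2$ is a linear form in the entries of $A^j$, where $A\equiv1\pmod4$ is a matrix of bounded size $d$. By Cayley--Hamilton applied to $A-1$, its $n$-th Mahler coefficient has absolute value at most $\min(1,4^{d-n})$.

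The functions satisfying these bounds and $|\varphi(0)|=1$ form a compact set of non-zero analytic functions, each with finitely many zeros. So there is $k=k(\eta)$ such that, for each of them, $|\varphi(j)|\le2^{-k}$ holds for a proportion at most $\eta$ of $j\in\bZ_2^*$. For such $j$ the map $g\mapsto g^j$ preserves Haar measure on $G_1$. By Fubini, applied on each coset, the set where $|f|\le2^{-k}$ has measure at most $\eta$ in $G$.

Finally, $f$ is a matrix coefficient of a representation of $G$ over $F$ of bounded dimension, built from the inductions of the $r_\xi$ and the regular representation of $G/G_1$. In the span of the right translates of $f$, take the lattice of functions bounded by $1$. The action of $G$ on this lattice modulo $2^k$ defines a quotient of order bounded in terms of $\eta$, through which $f$ modulo $2^k$ factors. This quotient gives the required field.
\end{proof}

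\begin{proof}[Proof of Proposition \ref{small}]
Fix $\eta$ and the corresponding $M$. Consider the non-trivial irreducible Artin characters $\psi$ of $\bQ$ that factor through a $2$-group of order at most $M$ and whose odd ramified primes have product $d_\psi\le N^{10}$. Their conductors are $\ll d_\psi^{O(1)}$. Put $\psi(p)=0$ at ramified primes. Call $\psi$ \emph{exceptional} if
$$\Big|\sum_{N^\eta<p\le N}\psi(p)\frac{\log p}p\Big|\ge\frac\eta M\log N.$$
By the effective Chebotarev theorem \cite{LO} and Siegel's bound, $d_\psi$ then exceeds any fixed power of $\log N$.

We claim that the number $R$ of exceptional characters is at most $(\log N)^{O(1)}$. At the cost of a factor $O(\log N)$ in $R$, we may assume that for all of them the part of the sum with $X<p\le2X$ has absolute value $\gg1$, for one $X\ge N^\eta$. Extend $\psi$ multiplicatively to squarefree integers, raise to a fixed power $k$, and drop the negligible terms with a repeated prime. With $Y=X^k$ we obtain
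$$\Big|\sum_{n\le2^kY}b_n\psi(n)\Big|\gg1,\qquad\sum|b_n|^2\ll(\log N)^{2k}/Y,$$
where $b_n$ is supported on squarefree $n$ and does not depend on $\psi$.

Finite $2$-groups are monomial, so $L(s,\psi\otimes\overline{\psi'})$ is a product of entire Hecke $L$-functions when $\psi\ne\psi'$. Moving the contour to $\Re s=3/4$ gives
$$\sum_{n\text{ squarefree}}\psi(n)\overline{\psi'(n)}e^{-n/Y}\ll Y^{3/4}N^{C_1},$$
with $C_1$ depending only on $M$. For $\psi=\psi'$ the sum is $\ll Y(\log Y)^M$. The Hal\'asz--Montgomery inequality now yields
$$R^2\ll(\log N)^{2k+M}\big(R+R^2Y^{-1/4}N^{C_1}\big).$$
Taking $k$ large proves the claim.

Choose $D\le N$ and $0\le b<D$ maximizing $D^{1/4}\#I_0$, where $I_0=\{n:b+Dn\in I\}$. Then $\#I_0\ge mN^{-1/4}\to\infty$. By maximality, two random elements of $I_0$ are distinct and congruent modulo $d$ with probability at most $d^{-1/4}$. Five random elements form a quintuple with probability $1-o(1)$. If $d_\psi\mid\Delta$, one of the ten differences is a multiple of a divisor $d\ge d_\psi^{1/10}$ of $d_\psi$. This has probability $\ll d_\psi^{-1/50}$. Hence for some quintuple no exceptional $\psi$ has $d_\psi\mid\Delta$.

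Apply Lemma \ref{field} to this quintuple, and expand the indicator function of the union of Frobenius classes in irreducible characters. There are at most $M$ coefficients, each of modulus at most $1$, and the trivial character has coefficient at most $\eta$. So the primes $p\mid q$ in $(N^\eta,N]$ contribute at most $(2\eta+o(1))\log N$. The smaller primes contribute at most $\eta\log N+O(1)$.
\end{proof}

\section{Split coverings: the technique}\label{hodge}

Let $S\subset I$ have $s$ elements. A \emph{split covering of type $(S,j)$} is a geometrically connected Galois covering $X\to\bP^1$ over $\bQ$, with group $\Gamma\ne1$, such that:
\begin{itemize}
\item $\Gamma$ has a normal series of length $j$ with elementary abelian $2$-groups as factors;
\item it ramifies only over the $B_i$, $i\in S$, with index at most $2$;
\item all the points above $P$ and $T$ are rational.
\end{itemize}
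For $s>0$ even, $u^2=\prod_{i\in S}(t+i)$ is an example with $j=1$. We call $S$ \emph{$y$-even} if it is non-empty, $s$ is even, and each residue class modulo each odd prime $p\le y$ contains an even number of elements of $S$.

We use the Hodge index theorem of Faltings and Hriljac in the form given by Bost \cite[\S5]{Bo}: on a regular projective arithmetic surface, a real arithmetic divisor of generic degree $0$, with a Green function of class $L^2_1$, has self-intersection at most $0$. The idea of lifting Green functions of domains to a covering also comes from \cite{Bo}.

\begin{prop}\label{index}
\mbox{}
\begin{enumerate}
\item If there is a split covering of type $(S,j)$ with $\#\Gamma\ge h$ and $j=o(h)$, then $L\ll s(\log N+j)$.
\item Uniformly for $1\le y\le N$ and $y$-even $S$,
$$|\widehat\nu(S)|\le\big((s-2)h+O(\log N)\big)^{1/2}\big(\log(N/y^2)+o(\log N)\big)^{1/2}+O(\log N).$$
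\end{enumerate}
\end{prop}

\begin{proof}
Take a split covering of type $(S,j)$, and regard $P$, $T$ and the $B_i$ as sections of $\bP^1_\bZ$. The section $T$ meets no $B_i$. Blow up points of $P$ until it meets no $B_i$, $i\in S$; over $p$ this takes $\max_{i\in S}v_p(a+qi)$ steps. Then perform $2j$ rounds of blowing up the points of $P\cup T$ over $2$.

We claim that the normalization of this model in $X$ is \'etale along $P\cup T$. At a closed point of either section the completed local ring is $\bZ_p[[u]]$. The covering is \'etale over $\bZ_p[[u]][1/p]$ and split at $u=0$. For odd $p$, Abhyankar's lemma shows that it is trivial. For $p=2$, start before the last $2j$ rounds. The first layer is obtained by extracting square roots of units of the principal ring $\bZ_2[[u]][1/2]$. As it splits at $u=0$, these units may be taken in $1+u\bZ_2[[u]]$. Two blow-ups replace $u$ by $4u$ and make them squares. Repeating this for each layer proves the claim. We resolve the singularities of the normalization, which does not affect the \'etale locus.

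Equip $P$ and $T$ with the Green functions of $\Omega$ with these poles, extended by $0$. Their self-intersections are the degrees of their normal bundles, metrized by the conformal radii of $\Omega$. The radius at $T$ is $4/N$ in the coordinate $1/t$, and at a point $t>0$ it is $4t(t+N)/N$. On $\bP^1_\bZ$ the two degrees are therefore $\log(4/N)$ and $\log(4a(a+qN)/N)$. A blow-up on a section over $p$ subtracts $\log p$. Since $a\ge q$, we get
\begin{equation}\label{self}
-P^2\le(s-2)h+2\log N+2j,\qquad -T^2\le\log N+2j .
\end{equation}
The local intersection of $P$ and $T$ is $w_v$ at $v\ne2$, and $(v_2(q)-2j)_+\log2$ at $2$.

Since $\Omega$ is simply connected, we may lift these divisors, with their Green functions, sheet by sheet. We obtain divisors $P_\gamma$ and $T_\gamma$, $\gamma\in\Gamma$. The $P_\gamma$ are pairwise orthogonal with $P_\gamma^2=P^2$, and likewise the $T_\gamma$. Moreover $P_\gamma\cdot T_{\gamma'}=\nu_\Gamma(\gamma^{-1}\gamma')$, where the measure $\nu_\Gamma$ places each local intersection of $P$ and $T$ at a single element of $\Gamma$.

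(1) Let $\psi$ be $\nu_\Gamma$ minus its mean value. The measure $\nu_\Gamma$ has mass $\sim h$. It has $O(h/L)$ atoms, because $q$ has $O(h/L)$ prime factors. Hence $\|\psi\|_2^2\ge\sum_\gamma\nu_\Gamma(\gamma)^2-O(h)\gg hL$. The divisors $P_1-(\#\Gamma)^{-1}\sum P_\gamma$ and $\sum\psi(\gamma)T_\gamma$ have degree $0$ and intersection number $\|\psi\|_2^2$. The Hodge index theorem and Cauchy--Schwarz give $\|\psi\|_2^2\le|P^2|\,|T^2|$. Now use \eqref{self}.

(2) Use the double covering above. Before the other blow-ups, for each odd $p\le y$ blow up the $r_p$ points in which the $B_i$, $i\in S$, meet the fibre over $p$. If $P$ passes through one of them, this counts as the first step of its separation, so \eqref{self} is unchanged. The strict transform $M_p$ of the fibre has $M_p^2=-r_p\log p$ and $M_p\cdot T=\log p$.

As $S$ is $y$-even, $\prod_{i\in S}(t+i)$ has even order along $M_p$ and along every curve meeting it. So the covering is \'etale along $M_p\cong\bP^1$. Its preimage consists of two disjoint copies $M_{p,\pm}$, meeting the two lifts $T_\pm$ respectively. Put
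$$D_P=P_+-P_-,\qquad D_T=T_+-T_-+\sum_p\frac{M_{p,+}-M_{p,-}}{r_p},\qquad E=\sum_p\frac{\log p}{r_p}.$$
Then $D_P^2=2P^2$ and $D_T^2=2(T^2+E)$. In particular $E\le-T^2\ll\log N$.

Near $T$ the two branches are $u=\pm t^{s/2}\prod(1+i/t)^{1/2}$, while $u=t^{s/2}\prod(x_i/x_0)$ at $P_+$. So at the place $v$, the point $P_+$ meets the lift of $T$ with sign $\prod_{i\in S}\epsilon_v(i)$. Therefore $D_P\cdot D_T=2\widehat\nu(S)+O(E)$. Finally, $r_p\le(p+1)/2$ for $p\nmid q$, so $E\ge2\log y-o(\log N)$ by Proposition \ref{small}. We conclude by Cauchy--Schwarz as before.
\end{proof}

\section{Towers of split coverings}\label{towers}

\begin{prop}\label{loglog}
We have $L\le N^{(1-\alpha)/2+o(1)}$.
\end{prop}

By Proposition \ref{index}(1), we need large split coverings with few branch points. Towers with a split rational point were studied in \cite{FKV}. We construct ours with a quiver version of the argument of Golod and Shafarevich \cite{GS}.

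\begin{lemma}\label{golod}
Consider a graph on a set $S$ of $s$ vertices, with minimum degree $\delta\ge4$. Let $\Pi$ be a pro-$2$ group with generators $g_i$, $i\in S$, and with the following relators, in which $u$ denotes varying elements of the free pro-$2$ group:
\begin{itemize}
\item[(i)] the squares $g_i^2$;
\item[(ii)] for each non-adjacent pair $i\ne j$, between $1$ and $r$ commutators $[g_i,ug_ju^{-1}]$;
\item[(iii)] for each $i$, at most $r$ commutators $[u,g_i]$;
\item[(iv)] at most $r$ further elements $u$.
\end{itemize}
If $\delta^2\ge16rs$, then for each $n\ge2$ the group $\Pi$ has a finite quotient of order at least $(2^{n-1}-1)/s$, with a normal series of length $\lceil\log_2n\rceil$ whose factors are elementary abelian.
\end{lemma}

\begin{proof}
Take the completed path algebra over $\mathbb F_2$ with vertex idempotents $e_i$ and one arrow $Y_{ij}=e_iY_{ij}e_j$ for each $i\ne j$. Put $Y=\sum Y_{ij}$, and map the free group to the units by $g_i\mapsto1+Ye_i$. This kills (i), because $e_iYe_i=0$. Let $A$ be the quotient by the closed ideal generated, for the relators of types (ii), (iii) and (iv) respectively, by
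$$e_iuYe_j,\ \ e_ju^{-1}Ye_i;\qquad(u-1)Ye_i,\ \ e_i(u^{-1}-1)Y;\qquad(u-1)Y.$$
Every relator then acts trivially by left multiplication on the right ideal $YA$. For (ii), both products of $Ye_i$ and $uYe_ju^{-1}$ vanish. For (iii), $uYe_iu^{-1}Y=Ye_iY$. For (iv) it is clear.

Choose one relator of type (ii) for each non-adjacent pair. Its two relations are $Y_{ij}$ and $Y_{ji}$ plus longer paths, so they serve to eliminate these two arrows. Thus $A$ is a quotient of the completed path algebra of our graph, with both orientations on each edge. All remaining relations lie in the square of the arrow ideal. After decomposing them by the idempotents, there are at most $4r$ of the form $e_k(\cdots)e_l$ for each $(k,l)$.

Let $\fm$ be the arrow ideal of $A$, let $a_n(l)=\dim(A/\fm^n)e_l$, and let $a_n=\sum_la_n(l)$. Right multiplication by the arrows $Y_{il}$ gives a surjection
$$\bigoplus_{i\text{ adjacent to }l}(A/\fm^n)e_i\longrightarrow(\fm/\fm^{n+1})e_l .$$
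Its kernel is generated, as a left module, by the relations ending in $e_l$. One that begins with $e_k$ generates a quotient of $(A/\fm^{n-1})e_k$. Summing over $l$ gives $a_{n+1}\ge\delta a_n-4rs\,a_{n-1}$. Since $a_0=0$ and $a_1=s$, induction gives $a_{n+1}\ge\delta a_n/2$, and so $a_n\ge2^{n-1}s$.

Let $\Gamma$ be the image of $\Pi$ acting on $Y(A/\fm^n)$. The elements $e_k(\gamma Y)e_l$, $\gamma\in\Gamma$, span $\fm/\fm^n$. Hence $s^2\#\Gamma\ge a_n-s$. The subgroups $1+\fm^{2^i}$ induce the required normal series.
\end{proof}

For $S\subset I$, let $\pi$ be the geometric pro-$2$ fundamental group of $\bP^1\setminus\{B_i:i\in S\}$, based at $T$, modulo the squares of the inertia generators. It is generated by the $g_i$, subject to $g_i^2=1$ and $\prod g_i=1$. The rational point $T$ gives an action of $G_\bQ$ on $\pi$, which sends each $g_i$ to a conjugate. The torsor of paths from $T$ to $P$ gives a cocycle $c:G_\bQ\to\pi$. The resulting homomorphism $G_\bQ\to\pi\rtimes\mathrm{Aut}(\pi)$ has pro-$2$ image, since the action on the Frattini quotient of $\pi$ is trivial.

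We say that $\sigma\in G_\bQ$ \emph{fixes} a finite quotient $\phi:\pi\to\Gamma$ if $\phi\circ\sigma=\phi$ and $\phi(c(\sigma))=1$. Such $\sigma$ form a closed subgroup. If it is all of $G_\bQ$, then $\phi$ extends to $\pi\rtimes G_\bQ$ and kills the sections given by $T$ and $P$. It then defines a split covering.

\begin{lemma}\label{inertia}
Fix an inertia group at an odd prime $p$. There are conjugates $g_{i,p}$ of the $g_i$ such that this inertia group fixes $\phi$, provided $\phi(g_{i,p})$ and $\phi(g_{j,p})$ commute whenever $i\equiv j\pmod p$.
\end{lemma}

\begin{proof}
We use the usual comparison with topological monodromy (cf.\ \cite{HY}). Replace $p$ by a variable $Z$ in the $p$-adic digit expansions of the $-i$ and of $a/q$ (of $q/a$ if $p\mid q$). Over $\bZ_p^{\rm ur}[[Z]][1/Z]$ the resulting sections $B_i$ are disjoint from each other and from $P$ and $T$. So the pro-$2$ fundamental groups and path torsors of the fibres are locally constant \cite[XIII]{SGA}. By Abhyankar's lemma the base has pro-$2$ fundamental group $\bZ_2(1)$, generated by a loop around $Z=0$. Specializing to $Z=p$, we see that it suffices to treat the monodromy of the complex family along a small circle $|Z|=\text{const}$.

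This monodromy is induced by a homeomorphism supported in small disjoint discs, one for each residue class. Let the $g_{i,p}$ be standard generators of the fundamental groups of these punctured discs. By hypothesis, $\phi$ kills every loop in a disc whose winding numbers about the punctures are all even.

The homeomorphism changes an arc crossing a disc by a loop with all winding numbers $0$. If $P$ lies in a punctured disc, then $p\nmid q$. In that case the last segment of a path to $P$ changes by a loop whose winding number about $B_i$ is $\pm v_p(a/q+i)=\pm2v_p(x_i)$. So the monodromy fixes $\phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loglog}]
Fix $\beta$ with $(1-\alpha)/2<\beta<\alpha$, fix $\eps>0$ with $2\beta-3\eps>1-\alpha$, and put $y=N^{\beta-\eps}$. Let $D$ be the largest power of $2$ not exceeding $m/N^\beta$. Choose $m'=\lceil N^\beta\rceil$ elements of $I$ in one class modulo $D$. The odd parts of their differences are at most $2N^{1-\alpha+\beta}$.

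We count as in the larger sieve \cite{Ga}. For odd $p\nmid q$, a proportion at least $2/(p+1)-1/m'$ of these differences are multiples of $p$. By Proposition \ref{small}, the odd primes up to $y$ contribute on average at least $2\log y-o(\log N)$ to the logarithm of a difference. The primes above $y$ therefore contribute on average at most $(1-\alpha-\beta+2\eps+o(1))\log N$. Since $1-\alpha-\beta+2\eps<\beta-\eps$, a positive proportion of the differences have no prime factor above $y$. Join such pairs by an edge, and pass to an induced subgraph, on a set $S$, with minimum degree $\delta\gg m'$.

For each odd $p$ choose an inertia element $\sigma_p$ that moves $\sqrt p$. Together with two suitable inertia elements at $2$, these generate the maximal elementary abelian $2$-quotient of $G_\bQ$, hence every pro-$2$ quotient. Let $\Pi$ be the quotient of $\pi$ by the following relations:
\begin{itemize}
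\item $\sigma(g_i)=g_i$ for all $i$, and $c(\sigma)=1$, for each chosen $\sigma$ belonging to a prime up to $y$;
\item $[g_{i,p},g_{j,p}]=1$ for $p>y$ and $i\equiv j\pmod p$.
\end{itemize}
By Lemma \ref{inertia}, every non-trivial finite quotient of $\Pi$ defines a split covering. Lemma \ref{golod} applies with $r=y$, because $y=o(m')$. With a suitable $n\asymp L+\log N$, it gives a split covering with $\#\Gamma\ge h$ and $j\ll\log(L+\log N)$. By Proposition \ref{index}(1), $L\ll N^\beta(\log N+\log L)$. Let $\beta$ decrease to $(1-\alpha)/2$.
\end{proof}

\section{The large primes dividing the difference}\label{large}

In this section we assume that $L\gg\log N$. Passing to a subsequence, we also assume that $\log L/\log N\to\lambda$. By Proposition \ref{loglog}, $0\le\lambda\le(1-\alpha)/2<\alpha$. Put
$$\tau=\begin{cases}\alpha&\text{if }\lambda>1-5\alpha/3,\\ 1-2\alpha/3&\text{otherwise,}\end{cases}\qquad\qquad\kappa=\frac{\tau}{\tau-\alpha+\lambda}.$$

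\begin{prop}\label{sparse}
For fixed $0<\kappa'<\kappa$, the places with $w_v<\kappa'L$ have total weight $o(h)$.
\end{prop}

Let $V=\{\pm x_i:i\in I\}$. For $z\in V$, let $u_z$ be the product of the $p^{v_p(q)}$ over the odd $p\mid q$ with $z\equiv-x_0\pmod p$. Let $z=\pm x_i$ and $z'=\pm x_j$ with $i\ne j$. Since $(z+z')(z-z')=q(i-j)$, we may write
\begin{equation}\label{cdef}
z+z'=4^e\,\frac{u_zu_{z'}}{\gcd(u_z,u_{z'})^2}\,c(z,z'),\qquad c(z,z')\in\bZ,\quad4\nmid c(z,z').
\end{equation}
Here $c(z,z')=c(z',z)=-c(-z,-z')$. The integer $|c(z,z')c(z,-z')|$ has the same odd part as $|i-j|$, and is at most $4N$.

\begin{lemma}\label{clarge}
For fixed $\eps>0$, only $o(m^2)$ pairs $(z,z')$ have $|c(z,z')|<m^{2/3-\eps}$.
\end{lemma}

\begin{proof}
By Proposition \ref{small}, there are $D=m^{2/3+o(1)}$ and a set $\cL$ of $D^{1-o(1)}$ primes in $(D,2D]$ not dividing $q$. Each difference $i-j$ is divisible by $O(1)$ of them. After discarding half of $\cL$, each $\ell\in\cL$ divides $i-j$ for $O(m^2/\#\cL)$ pairs $i\ne j$.

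For $(z,z')\in V^2$ consider the vector $\mathbf v=(\chi_\ell((z+z')u_zu_{z'}))_{\ell\in\cL}$, and let $G=\sum\mathbf v\mathbf v^{\mathsf T}$. The diagonal entries of $G$ are at most $4m^2$. For a primitive character $\chi$ modulo $d$, the matrix $(\chi(x+y))_{x,y\bmod d}$ has norm $\sqrt d$. So for $\ell\ne\ell'$,
$$|G_{\ell\ell'}|\le\sqrt{\ell\ell'}\,\#\{(z,z'):z\equiv z'\bmod\ell\ell'\}\ll D(e_{\ell\ell'}+m),$$
where $e_{\ell\ell'}$ counts the pairs $i\ne j$ with $\ell\ell'\mid i-j$. We have $\sum_{\ell'}e_{\ell\ell'}\ll m^2/\#\cL$. Thus $G$ is the sum of a matrix of operator norm at most $m^{2+o(1)}$ and a matrix with entries $O(Dm)$.

Put $C=m^{2/3-\eps}$, and suppose that $R$ pairs have $|c(z,z')|<C$. By \eqref{cdef}, their vectors are $(\chi_\ell(c(z,z')))_\ell$. They have squared length $\#\cL$ and span a space of dimension at most $2C$. Taking the trace of $G$ against the orthogonal projection on this space gives
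$$R\,\#\cL\ll Cm^{2+o(1)}+\sqrt C\,Dm\,\#\cL .$$
Hence $R\le m^{2-\eps/2+o(1)}$.
\end{proof}

We also need the quadratic large sieve of Heath-Brown \cite[Corollary 2]{HB}. Summing over the real primitive characters of conductor at most $Y$, one has
\begin{equation}\label{hb}
\sum_\chi\Big|\sum_{n\le Y}a_n\chi(n)\Big|^2\ll_\eps Y^{1+\eps}\sum_{n_1n_2\text{ a square}}|a_{n_1}a_{n_2}|.
\end{equation}
We use it in the way Linnik used the large sieve for the least non-residue.

\begin{proof}[Proof of Proposition \ref{sparse}]
Fix a small $\eps>0$. Below, $c_1,c_2,c_3$ are positive constants depending on $\eps$.

\emph{Step 1: a labelled graph.} Call the primes $\ell\in(m^{1-\eps},m/4]$ \emph{labels}. For each label, cut the classes of $I$ modulo $\ell$ into blocks of size $\lfloor m/(2\ell)\rfloor$, leaving out at most $m/2$ elements. The blocks contain $\gg m^2/\ell$ pairs, and a pair occurs for at most two labels. So we obtain $\gg m^2$ pairs $\{i,j\}$, and we fix one label for each.

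Remove the pairs for which one of the two numbers $|c(x_i,\pm x_j)|$ is less than $m^{2/3-\eps}$. By Lemma \ref{clarge}, a set $\cE$ of $\gg m^2$ pairs remains. For each of them choose a sign $s_{ij}$ such that its label $\ell$ divides $c(x_i,s_{ij}x_j)$. Draw the edges $\{x_i,s_{ij}x_j\}$ and $\{-x_i,-s_{ij}x_j\}$ on $V$, with label $\ell$. At most $m^\eps$ edges at a vertex have a given label. On each edge,
\begin{equation}\label{edge}
c(z,z')=\ell b,\qquad|c(z,z')|\le4Nm^{-2/3+\eps},\qquad|b|\le B:=4Nm^{-5/3+2\eps}.
\end{equation}
Since $B<m^{1-\eps}$, no label divides $b$.

\emph{Step 2: typical places.} Call $v$ \emph{typical} if $\epsilon_v(i)\epsilon_v(j)=s_{ij}$ for at least a third of $\cE$. By Proposition \ref{index}(2) with $y=1$, we have $\widehat\nu(S)=o(h)$ uniformly for $\#S\in\{2,4\}$. Expanding the square,
$$\sum_vw_v\Big(\sum_{\{i,j\}\in\cE}s_{ij}\epsilon_v(i)\epsilon_v(j)\Big)^2=o\big(h(\#\cE)^2\big).$$
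So the other places have total weight $o(h)$.

Let $X=e^{\kappa'L}$, and let $\cP$ be the set of typical odd primes $p\mid q$ with $p\le X$. It suffices to prove that
\begin{equation}\label{goal}
\#\cP\le X^{1/\kappa+O(\eps)},
\end{equation}
because then $\kappa'L(\#\cP+2)=o(h)$ for small $\eps$.

If $\tau=\alpha$, then $B=o(L)$ for small $\eps$. In that case, at the cost of a factor $3^{2B+1}=X^{o(1)}$, we assume that $\chi_p(b)$ is independent of $p\in\cP$ for each $|b|\le B$. In both cases we may assume that $\#\cP\ge X^\eps$.

For $p\in\cP$ let $M_p$ be the symmetric matrix on $V$ with entries $\chi_p(c(z,z'))$ on the edges and $0$ elsewhere. The $m$ vertices $z\equiv x_0\pmod p$ span at least $\#\cE/3$ edges. On these edges, \eqref{cdef} gives
$$\chi_p(c(z,z'))=\chi_p(2x_0)\chi_p(u_z)\chi_p(u_{z'}).$$
Therefore $\|M_p\|\ge c_1m$, and $\tr M_p^k\ge(c_1m)^k$ for every even $k$.

\emph{Step 3: many biased characters.} Fix a large integer $r$, and let $k$ be the largest even integer with $N^{(\tau+2\eps)k}\le X^r$. Since $L\gg\log N$, we have $k\ge2$ and $k=N^{\lambda+o(1)}$. Also $e^{k}=X^{o(1)}$.

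To a closed walk of length $k$ attach an integer $n$: the product of its labels if $\tau=\alpha$, and the product of its numbers $c(z,z')$ otherwise. By \eqref{edge}, $|n|\le X^r$. There are at most $(2m)^k$ closed walks. Expanding $\sum_p\tr M_p^k$, we find that at least $(c_2m)^k$ of them satisfy
\begin{equation}\label{bias}
\Big|\sum_{p\in\cP}\chi_p(n)\Big|\ge c_3^k\,\#\cP .
\end{equation}

If the integers of two walks have a square product, every label occurs an even number of times among their $2k$ steps. Then at most $k$ steps use a new label, and each other step has at most $km^\eps\le m$ choices. So there are at most $(2m)^24^k(2m)^k(km^\eps)^k$ such pairs of walks. By Cauchy--Schwarz, the integers in \eqref{bias} represent
$$\gg m^{-2}N^{(\alpha-\lambda-\eps)k}\gg N^{-2}X^{r\vartheta},\qquad\vartheta=\frac{\alpha-\lambda-\eps}{\tau+2\eps},$$
different square classes. Passing to the corresponding primitive characters, of conductor at most $4X^r$, changes the sum in \eqref{bias} by $O(\log X)$, which is negligible.

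Apply \eqref{hb} to $(\sum_{p\in\cP}\chi(p))^r$. We obtain
$$N^{-2}X^{r\vartheta}\big(c_3^k\,\#\cP\big)^{2r}\ll X^{r(1+\eps)}(\#\cP)^r,$$
and so $\#\cP\le N^{2/r}X^{1-\vartheta+\eps+o(1)}$. We have $1-\vartheta=1/\kappa+O(\eps)$, and $N^{2/r}\le X^\eps$ for large $r$. This proves \eqref{goal}.
\end{proof}

\section{The bound for the common difference}\label{end}

A measure made of heavy atoms must have a large Fourier coefficient of low degree. The next lemma is a weighted form of the linear programming bound for binary codes. Its proof follows \cite{FT,NS}.

\begin{lemma}\label{code}
Let $W\ge1$, and let $H_1$ be the total weight of the places with $w_v\ge W$. Let $k\ge1$ be an integer with $kW=o(H_1)$, let $s\ge2$ be even, and let $y\ge1$. Let $\Phi$ be the maximum of $|\widehat\nu(S)|$ over the $y$-even $S$ with $\#S\le s$, or $0$ if there are none. Then
$$\big(2-O(k^{-1/2})-o(1)\big)\sqrt{kWH_1}\le\Phi+2^{y^2}(H+1)^{k+1}(s/m)^{s/2},$$
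with an absolute implied constant.
\end{lemma}

\begin{proof}
Split the weights $w_v\ge W$ into pieces $b_1,\dots,b_n\in[W,2W]$, and let $\epsilon^{(1)},\dots,\epsilon^{(n)}$ be the corresponding sign vectors. Then $n\le H$ and $\sum b_l^2\ge WH_1$. Consider the graph on the subsets $U\subset\{1,\dots,n\}$ with $\#U\le k$, in which adding or removing $l$ is an edge of weight $b_l$. Let $\Lambda$ be the largest eigenvalue of its adjacency matrix $A$.

Let $\varphi_j$ be the unit vector supported on $\#U=j$ and proportional to $\prod_{l\in U}b_l$. If $e_j$ is the $j$-th elementary symmetric function of the $b_l^2$, then $(j+1)e_{j+1}\ge(WH_1-4jW^2)e_j$. Hence
$$\langle A\varphi_j,\varphi_{j+1}\rangle=(j+1)\sqrt{e_{j+1}/e_j}\ge\sqrt{(j+1)(WH_1-4jW^2)}.$$
Testing $A$ on the sum of the $\varphi_j$ with $k-\sqrt k\le j\le k$ shows that $\Lambda$ is at least the left side in the lemma.

Push a non-negative eigenvector for $\Lambda$ forward to $\{\pm1\}^I$ by $U\mapsto\prod_{l\in U}\epsilon^{(l)}$. Then sum its translates under the subgroup generated by $-1$ and by the vectors equal to $-1$ exactly on one residue class modulo an odd prime $p\le y$. This subgroup has order at most $2^{y^2}$. We obtain a non-zero function $f\ge0$ with $\nu*f\ge\Lambda f$, supported on at most $R=2^{y^2}(H+1)^k$ points. Its coefficient $\widehat f(S)=\sum_xf(x)\prod_{i\in S}x(i)$ vanishes unless $S$ is empty or $y$-even.

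Write
$$K(x)=\Big(\frac1m\sum_{i\in I}x(i)\Big)^s=\sum_{\#S\le s}K_S\prod_{i\in S}x(i).$$
Then $K\ge0$, $K(1)=1$, all $K_S\ge0$, and $K_\emptyset\le(s/m)^{s/2}$. Put $J=\langle f,K*f\rangle=\sum_SK_S\widehat f(S)^2$. We have $J\ge\sum_xf(x)^2\ge\widehat f(\emptyset)^2/R$. Therefore
$$\Lambda J\le\langle\nu*f,K*f\rangle=\sum_SK_S\,\widehat\nu(S)\widehat f(S)^2\le\Phi J+HK_\emptyset RJ.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
After passing to a subsequence, either $L=o(\log N)$ or the assumptions of section \ref{large} hold.

Suppose first that $L=o(\log N)$. Apply Lemma \ref{code} with
$$W=L/2,\qquad k=\lfloor\alpha\log N/(3L)\rfloor,\qquad s=2,\qquad y=1.$$
At most $\sqrt h+2$ places have $w_v<W$, so $H_1\sim h$. Also $k\to\infty$ and $kW\asymp\log N=o(h)$. The last term in the lemma is $o(1)$, and $\Phi\ll\log N$ by Proposition \ref{index}(2). Thus $\sqrt{h\log N}\ll\log N$, contrary to $h/\log N\to\infty$.

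In the second case fix $0<\kappa'<\kappa$ and a large $k$. Take $W=\kappa'L$ and $y=\sqrt L$, and let $s$ be the least even integer with
$$s\ge\frac{2(k+3)L}{(\alpha-\lambda)\log N}.$$
By Proposition \ref{sparse}, $H_1\sim h$. Since $s=N^{\lambda+o(1)}$, we have $(s/m)^{s/2}\le h^{-k-3+o(1)}$, so the last term in Lemma \ref{code} is $o(1)$. Proposition \ref{index}(2) gives
$$\Phi^2\le\Big(\frac{2(k+3)(1-\lambda)}{\alpha-\lambda}+o(1)\Big)hL,$$
whereas the lemma gives $\Phi^2\ge(4-O(k^{-1/2})-o(1))\,k\kappa'hL$. Let $N\to\infty$, then $k\to\infty$, then $\kappa'\to\kappa$. We obtain $2\kappa(\alpha-\lambda)\le1-\lambda$, that is,
\begin{equation}\label{final}
2\tau(\alpha-\lambda)\le(1-\lambda)(\tau-\alpha+\lambda).
\end{equation}

For either value of $\tau$, the left side decreases and the right side increases with $\lambda\in[0,1/3]$. If $\tau=\alpha$, then \eqref{final} therefore holds at $\lambda=(1-\alpha)/2$, where it reads $13\alpha^2-4\alpha-1\le0$. This is false for $\alpha>\theta$. If $\tau=1-2\alpha/3$, then \eqref{final} holds at $\lambda=1-5\alpha/3$, where it reads $3\alpha^2+5\alpha-3\le0$. This is false for $\alpha>0.47$.
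\end{proof}

\section{Consequences and comments}

\begin{proof}[Proof of Theorem \ref{main}]
(A) Dividing $q$ and $a$ by a common square changes neither $Q(N;q,a)$ nor the main term. So assume that $g=\gcd(q,a)$ is squarefree, and that $\varrho=\varrho(q,a)>0$. Then $\gcd(g,q/g)=1$. The congruence $x^2\equiv a$ has at most $2$ solutions modulo each odd prime power dividing $q$, and at most $4$ modulo the power of $2$. Hence $\varrho\ll_\eps q^\eps$.

We are counting the $x\ge0$ with $a\le x^2<a+qN$ in $\varrho$ classes modulo $q$. So the error in (A) is at most $\varrho$. The main term is at most $\varrho\sqrt{N/q}$.

Fix $\alpha\in(\theta,1/2)$, take $C\ge1$ as in Theorem \ref{height}, and assume $N\ge C$. If $q\le N^{C+1}$, the error is $O(N^\eps)$. If $q>N^{C+1}$, the main term is $O(1)$, and we claim that $Q(N;q,a)<N^\alpha+2$. The square terms are multiples of $g^2$, so their indices lie in one class modulo $g$. In particular $g<N$ if there are at least two of them. Dividing the terms of this class by $g^2$ gives a progression with difference $q/g>N^C$ and terms coprime to $q/g$. Theorem \ref{height} proves the claim.

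(S) The quantity $\varrho/\sqrt q$ is a product of local factors. The factor at $2$ is $\sqrt2$ if $v_2(q)=3$ and $a\equiv1\pmod8$, and at most $1$ otherwise. The factor at $3$ is $2/\sqrt3$ if $v_3(q)=1$ and $a\equiv1\pmod3$, and at most $1$ otherwise. Any other prime dividing $q$ contributes at most $2/\sqrt5$. So, unless $q=24$ and $a\equiv1\pmod{24}$, part (A) gives
$$Q(N;q,a)\le\sqrt{32N/15}+O(N^{0.48}).$$
For large $N$ this is less than $Q(N;24,1)=\sqrt{8N/3}+O(1)$.

It remains to compare the progressions $(24,1+24j)$. Let $p_0<p_1<\cdots$ be the generalized pentagonal numbers $0,1,2,5,7,\dots$ Then $Q(N;24,1+24j)$ counts the $p_i$ in $[j,j+N-1]$. Define $n$ by $p_n<N\le p_{n+1}$, so that $Q(N;24,1)=n+1$.

The gaps are $p_{2k-1}-p_{2k-2}=2k-1$ and $p_{2k}-p_{2k-1}=k$. Hence the spans $d_i=p_{i+n}-p_i$ satisfy $d_{i+2}>d_i$. Also $d_1=p_{n+1}-1$ and $d_2=p_{n+2}-2\ge p_{n+1}$. So $d_i\ge N$ for $i\ge2$, and the interval can contain $p_i,\dots,p_{i+n}$ only if $i\le1$. The case $i=0$ means $p_n-N<j\le0$. The case $i=1$ means $j=1$ and $N=p_{n+1}$. These cases exclude each other, so the interval never contains $n+2$ of the $p_i$. This proves (S).

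(SS) If $N=p_n+1$ is large, then $N<p_{n+1}$, and only $j=0$ remains.
\end{proof}

\begin{rem}
The proof shows more. If $Q(N;q,a)\ge N^\alpha$ for a fixed $\alpha>\theta$, then the error in (A) is $O_{\alpha,\eps}(N^\eps)$. If $\gcd(q,a)$ is squarefree and $Q(N;q,a)\ge\delta\sqrt N$, with $N$ large in terms of $\delta>0$, then $q$ is bounded in terms of $\delta$.
\end{rem}

\begin{rem}
Two questions remain open. We expect the error in (A) to be $O(N^\eps)$ for every progression, and we do not prove this. Also, our $N_0$ is not effective, because section \ref{five} uses Siegel's bound and \cite{OS}. Thus the Strong and Super--Strong Conjectures are still unproved for $53\le N<N_0$.
\end{rem}

\end{document}
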